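\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\db}{\bar\partial}

\title{Two dimensional string theory at large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

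\begin{abstract}
We study Polyakov's genus $h$ partition function $Z_h(R)$ of the $c=1$ string on a circle of radius $R$, with the Liouville factor defined by critical Gaussian multiplicative chaos. We prove that it grows like $(2h)!$ up to exponential factors and that $(Z_h(R)/Z_h(1))^{1/2h}$ converges to $\max(1,1/R)$. This is the large order behaviour predicted by matrix quantum mechanics, including its singularity at the self-dual radius. Along the way we determine the exponential growth of the theta series of the Jacobian for surfaces that converge locally to the hyperbolic plane.
\end{abstract}

\footnotesize
\noindent{\bf Key words or phrases:} Liouville Quantum Gravity, $c=1$ string, Gaussian multiplicative chaos, Weil--Petersson volumes, theta functions.

\noindent{\bf MSC subject classifications:} 81T30, 81T40, 60D05, 32G15, 14H42.
\normalsize

\section{Introduction}

Two dimensional string theory, or the $c=1$ string, is the model of random surfaces obtained by coupling Liouville gravity to one free boson. When the boson lives on a circle of radius $R$, the radius plays the role of an inverse temperature. The free energy is a formal series in the string coupling. Following Polyakov \cite{Pol}, its coefficient in genus $h\geq2$ is an integral over the moduli space of hyperbolic surfaces,
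\begin{equation}\label{polyakov}
Z_h(R)=\int_{\cM_h}Z_{\rm ghost}(\Sigma)\,Z_{{\rm boson},R}(\Sigma)\,Z_{\rm Liouville}(\Sigma)\,d\Sigma .
\end{equation}

The theory is believed to be equivalent to the quantum mechanics of a large Hermitian matrix (see the review \cite{Kle}). In 1990 Gross and Klebanov \cite{GK} solved the matrix model on a circle. Their solution predicts that
\begin{equation}\label{GK}
Z_h(R)=AB^h\,R\,(2h-3)!\times\Big(\text{coefficient of }t^{2h}\text{ in }\frac{t/2}{\sin(t/2)}\cdot\frac{t/2R}{\sin(t/2R)}\Big),
\end{equation}
where $A$ and $B$ depend on the cosmological constant and on conventions, but not on $h$ or $R$. The function in \eqref{GK} has poles at $2\pi$ and $2\pi R$. Hence two things should happen as $h\to\infty$:
\begin{equation}\label{pred}
C^{-h}(2h)!\leq Z_h(R)\leq C^h(2h)!\qquad\text{and}\qquad\Big(\frac{Z_h(R)}{Z_h(1)}\Big)^{1/2h}\longrightarrow\max\Big(1,\frac1R\Big).
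\end{equation}
The first statement is the growth that Shenker \cite{She} conjectured for closed strings, from which he inferred the size of nonperturbative effects. The second one does not depend on conventions. In physics it is read as an exchange of dominance, at the self-dual radius $R=1$, between two kinds of D-instantons (see \cite{AKK} for D-branes in this model).

Deriving such predictions from \eqref{polyakov} is an old problem. The integral has been evaluated in genus one \cite{BK}. Low order scattering amplitudes have been checked numerically \cite{BRY}, and the genus two integral is studied in \cite{CWYZ}. In large genus, Gross and Periwal \cite{GP} argued that the perturbation series of the critical string, with a cutoff, diverges. The volume of $\cM_h$ itself is known to grow like $(2h)!$, with precise asymptotics \cite{Mir2,MZ}.

A mathematical meaning for the Liouville factor came with the work of David, Kupiainen, Rhodes and Vargas \cite{DKRV} on the sphere. Their idea is to integrate the constant mode of the field against Lebesgue measure. The linear term of the action confines this mode on one side and the exponential term on the other, and the functional integral becomes a negative moment of Gaussian multiplicative chaos. Guillarmou, Rhodes and Vargas \cite{GRV} extended the construction to higher genus and proved that Polyakov's integral converges for a noncompact boson. To our knowledge theirs is the best rigorous result on \eqref{polyakov}. It concerns a fixed genus, and it gives no information on the dependence on $h$ or $R$.

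In this paper we prove both statements in \eqref{pred}, for every $R>0$ (Theorem \ref{main}). We do not prove the exact formula \eqref{GK}; see Section \ref{sec:persp} for what remains open.

The proof has two parts. In the first, we use the idea of \cite{DKRV} in about $h$ small discs at once, each circle average serving as a local constant mode. This bounds the Liouville factor uniformly in the genus and up to the boundary of moduli space. It follows that \eqref{polyakov} is carried by surfaces which look like the hyperbolic plane around most of their points.

In the second part we show that, on such surfaces, the sum over winding sectors of the boson has the same exponential rate for all $R\geq1$ (Theorem \ref{jac}). This sum is the theta series of the Jacobian lattice. Unless the surfaces are severely pinched, its rate turns out to be that of a random lattice, although Buser and Sarnak \cite{BS} showed that Jacobians always have unusually short vectors. A transition located at a self-dual point is reminiscent of the discrete Gaussian chain of Kjaer and Hilhorst \cite{KH}, but our method is different. It combines Fay's factorization \cite{Fay}, which underlies bosonization \cite{ABMNV}, with a curvature computation in the spirit of Quillen \cite{Qui} and Berndtsson \cite{Ber}.

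\section{Background}

Throughout, $C$ denotes constants which depend neither on the genus nor on the surface. They may depend on the cosmological constant $\mu>0$ and on the parameters shown as subscripts.

\subsection{Hyperbolic surfaces}

Let $\Sigma$ be a closed oriented hyperbolic surface of genus $h\geq2$, with area $V=4\pi(h-1)$. Let $0=\lambda_0<\lambda_1\leq\dots$ be the eigenvalues of its Laplacian $\Delta$. We write $A_\rho(\Sigma)$ for the area of $\{\inj<\rho\}$. A sequence of surfaces {\it converges to the hyperbolic plane $\HH$}, in the sense of Benjamini and Schramm, if $A_\rho/V\to0$ for every $\rho$.

A primitive closed geodesic $e$ is {\it short} if its length $\ell_e$ is at most $1/10$. There are at most $3h-3$ short geodesics, and we set
$$\cL=\sum_{e\text{ short}}\ln(1/\ell_e).$$
Near $e$ the metric is $d\sigma^2+\ell_e^2\cosh^2\!\sigma\,d\theta^2$, with $\theta\in\R/\Z$. Let $\cC_e(a)=\{\ell_e\cosh\sigma<a\}$. By the collar theorem \cite[Ch.~4]{Bus}, the cylinders $\cC_e(2)$ are embedded and disjoint, and $\inj\geq1/20$ on the thick part $\Sigma^\circ=\Sigma\setminus\bigcup_e\cC_e(1)$. Each $\cC_e(1)$ has area at least $1$ and lies in $\{\inj<1\}$, so there are at most $A_1$ short geodesics. By \cite[Thm.~6.6.4]{Bus},
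\begin{equation}\label{count}
\#\{\text{oriented closed geodesics of length}\leq L,\text{ not iterates of short ones}\}\leq Che^L .
\end{equation}

Set $r=1/200$ and choose a maximal $2r$-separated family $x_1,\dots,x_n$ in $\Sigma^\circ$. The discs $B_i=B(x_i,r)$ are disjoint, so $n\leq Ch$. For each short $e$ and each of the two boundary circles of $\cC_e(1)$, choose a point $x_{i(e,\pm)}$ within distance $2r$ of the point $\theta=0$ of that circle. The indices $i(e,\pm)$ are all distinct. For a function $u$, let $\xi_i(u)$ be its mean on $\partial B_i$, and let $\eta_e^\pm(u)$ be its means on the two boundary circles of $\cC_e(1/2)$.

The next three lemmas use standard geometry and are proved in the appendix.

\begin{lemma}{\bf (Cells)}\label{cells}
There is a partition of $\Sigma$ into sets $D_i\supset B_i$ of area $|D_i|\leq C$ such that, for all $u\in H^1(\Sigma)$,
$$\sum_i\int_{D_i}(u-\xi_i(u))^2+\sum_{e,\pm}\big(\eta_e^\pm(u)-\xi_{i(e,\pm)}(u)\big)^2\leq C\int_\Sigma|\nabla u|^2 .$$
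\end{lemma}

\begin{lemma}{\bf (Disjoint geodesics)}\label{disjoint}
For $\rho\geq1$, there is a family of at least $A_\rho/C_\rho$ pairwise disjoint simple closed geodesics, of length less than $2\rho$, which contains all the short geodesics.
\end{lemma}

\subsection{Winding sectors}

We identify $H^1(\Sigma,\Z)$ with the lattice of harmonic $1$-forms with integer periods, with norm $\|\omega\|^2=\int\omega\wedge*\omega$. Its theta series is
$$\Theta_\Sigma(R)=\sum_{\omega\in H^1(\Sigma,\Z)}e^{-\pi R^2\|\omega\|^2}.$$
The partition function of the boson with values in $\R/2\pi R\Z$ and action $\frac1{4\pi}\int|dx|^2$ is proportional to $R\,(\det'\Delta/V)^{-1/2}\,\Theta_\Sigma(R)$. The lattice has covolume one, and the Hodge star maps it isometrically onto its dual. Poisson summation therefore gives the T-duality relation
\begin{equation}\label{dual}
\Theta_\Sigma(R)=R^{-2h}\,\Theta_\Sigma(1/R).
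\end{equation}

\begin{lemma}{\bf (Small eigenvalues)}\label{small}
There is an absolute constant $\delta\in(0,1)$ with the following properties. Let $E_\delta$ be the span of the eigenfunctions with $\lambda_j\leq\delta$, and let $\cS=\sum_{0<\lambda_j\leq\delta}\ln(1/\lambda_j)$. Then $\|u\|_2^2\leq C\sum_i\xi_i(u)^2$ for $u\in E_\delta$, and
$$\cS\leq\cL+Ch,\qquad\Theta_\Sigma(1)\leq C^he^{(\cL-\cS)/2}.$$
\end{lemma}

\subsection{Gaussian free field and critical chaos}\label{sec:gmc}

Let $X$ be the Gaussian free field (GFF) with zero mean on $\Sigma$, with covariance $2\pi\Delta^{-1}$. As in \cite{DKRV}, we let $\mathbf m$ be the infinite measure that describes $\phi=c+X$ when $c$ is distributed according to Lebesgue measure on $\R$. It has the domain Markov property. Given $\phi$ outside finitely many disjoint discs and annuli, the field in each of them is the harmonic extension of its boundary values plus an independent Dirichlet GFF.

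Matter of central charge one corresponds to the critical Liouville parameters $\gamma=Q=2$. With $X_\epsilon$ the circle average, the measures
$$M_\epsilon=(-\ln\epsilon)^{1/2}\epsilon^2e^{2X_\epsilon}\,dv$$
converge in probability to the critical chaos $M$. We write $M_\phi=e^{2c}M$. We shall use the following facts \cite{DRSV1,DRSV2,Pow}, \cite[Sect.~3]{GRV}.
\begin{enumerate}
\item[(a)] Adding a continuous function $f$ to the field multiplies $M$ by $e^{2f}$. Multiplying the metric by $\Omega^2$ multiplies $M$ by $\Omega^4$.
\item[(b)] For the Dirichlet GFF in the unit disc, the mass of $\{|z|\leq1/2\}$ has negative moments of all orders.
\item[(c)] Suppose that the covariance is $-\ln d(x,y)+O(1)$ on an embedded disc of radius $3r$. Then the $M_\epsilon$-mass of the concentric disc of radius $2r$ has a moment of order $1/2$ bounded in terms of the $O(1)$ only, uniformly in small $\epsilon$.
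\end{enumerate}
Fact (c) follows by comparison with a fixed field through Kahane's inequality \cite{Kah}.

By Gauss--Bonnet, the curvature term in the Liouville action contributes the factor $e^{4(h-1)c}=e^{\frac1\pi\int\phi}$. The Liouville partition function of \cite{GRV} is thus $(\det'\Delta/V)^{-1/2}\Lambda(\Sigma)$, where
\begin{equation}\label{Lambda}
\Lambda(\Sigma)=\int e^{\frac1\pi\int\phi-\mu M_\phi(\Sigma)}\,d\mathbf m=\tfrac12\,\mu^{2-2h}\,\Gamma(2h-2)\,\E\big[M(\Sigma)^{2-2h}\big].
\end{equation}

\subsection{Determinants and Weil--Petersson volumes}

The Selberg zeta function is $\zeta_\Sigma(s)=\prod_\beta\prod_{k\geq0}(1-e^{-(s+k)\ell_\beta})$, where $\beta$ runs over oriented primitive closed geodesics. Up to absolute constants raised to the power $h-1$, the determinant $\det'\Delta$ equals $\zeta'_\Sigma(1)$ and the ghost factor equals $\zeta_\Sigma(2)$ \cite{DP,Sar}.

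We write $d\Sigma$ for the Weil--Petersson measure and $V_{g,n}(\ell_1,\dots,\ell_n)$ for the volumes of moduli spaces of bordered surfaces. With $V_{g,n}=V_{g,n}(0,\dots,0)$, Mirzakhani's estimates \cite[Sect.~1.2 and Lemma 3.2]{Mir2} give
\begin{equation}\label{vol}
V_{g,n}(\ell)\leq e^{\sum\ell_i/2}V_{g,n},\qquad V_{g,n}\leq C^{2g-2+n}(2g-2+n)!,\qquad V_{h,0}\geq C^{-h}(2h)! .
\end{equation}
(For the second bound, use $V_{g-1,n+4}\leq V_{g,n+2}$ to reduce to $n\leq3$.) By \cite{Mir2,MP}, there is $\lambda_*>0$ such that for large $h$ the surfaces with
\begin{equation}\label{nice}
\text{no short geodesic}\qquad\text{and}\qquad\lambda_1\geq\lambda_*
\end{equation}
occupy at least half of the volume of $\cM_h$.

\section{The string partition function at large genus}

Before the precise statements, here is a heuristic reason for the role of $R=1$. A simple closed geodesic of length $\ell$ with a wide collar is Poincar\'e dual to a form with $\|\omega\|^2\approx\ell/\pi$. It therefore contributes about $e^{-R^2\ell}$ to $\Theta_\Sigma(R)$. There are about $e^\ell/\ell$ closed geodesics of length up to $\ell$, so a dilute gas of them is stable exactly when $R>1$. This picture says nothing about dense configurations, and we shall not use it.

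\begin{definition}{\bf (String partition function)}
We set
$$F(\Sigma)=\frac{V\zeta_\Sigma(2)}{\zeta'_\Sigma(1)}\,\Lambda(\Sigma),\qquad Z_h(R)=R\int_{\cM_h}F(\Sigma)\,\Theta_\Sigma(R)\,d\Sigma .$$
\end{definition}

This is \eqref{polyakov}, up to a factor $AB^h$ independent of $R$. Such a factor has no effect on \eqref{pred}.

\subsection{Large order behaviour and the self-dual radius}

\begin{theorem}{\bf (Large order behaviour)}\label{main}
For all $\mu>0$ and $R>0$ there is $C_R$ such that
$$C_R^{-h}(2h)!\leq Z_h(R)\leq C_R^h(2h)!\qquad\text{for all }h\geq2.$$
Moreover
$$\lim_{h\to\infty}\Big(\frac{Z_h(R)}{Z_h(1)}\Big)^{1/2h}=\max\Big(1,\frac1R\Big).$$
\end{theorem}

The theorem rests on two results. The first says which surfaces carry the integral. Its analogue for the Weil--Petersson measure is due to Monk \cite{Monk}.

\begin{proposition}{\bf (Typical surfaces)}\label{typical}
Let $\nu_h=F(\Sigma)\Theta_\Sigma(1)\,d\Sigma$, a measure of total mass $Z_h(1)$. Then
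$$C^{-h}(2h)!\leq\int_{\cM_h}F\,d\Sigma\leq Z_h(1)\leq C^h(2h)! .$$
Furthermore there is $K_0$ such that, for all $\rho\geq1$ and $\epsilon>0$,
$$\nu_h\big(\cL>K_0h\ \text{ or }\ A_\rho>\epsilon h\big)=o(Z_h(1))\qquad\text{as }h\to\infty .$$
\end{proposition}

The second is deterministic.

\begin{theorem}{\bf (Theta series of Jacobians)}\label{jac}
Consider a sequence of surfaces converging to $\HH$.
\begin{enumerate}
\item If $\cL=O(h)$, then $\Theta_\Sigma(1)\leq e^{o(h)}\,\Theta_\Sigma(R)$ for every $R\geq1$.
\item If $\cL=o(h)$, then $\Theta_\Sigma(R)^{1/2h}\to\max(1,1/R)$ for every $R>0$.
\end{enumerate}
\end{theorem}

\noindent{\it Proof of Theorem \ref{main}.} By \eqref{dual} we have $Z_h(R)=R^{2-2h}Z_h(1/R)$, so we may assume $R\geq1$. Then $1\leq\Theta_\Sigma(R)\leq\Theta_\Sigma(1)$, whence
$$R\int F\,d\Sigma\leq Z_h(R)\leq R\,Z_h(1).$$
Together with Proposition \ref{typical}, this gives the two-sided bound and the upper bound on the limit.

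By a diagonal argument, there are $\rho_h\to\infty$ and $\epsilon_h\to0$ such that the set $\mathcal G_h=\{\cL\leq K_0h,\ A_{\rho_h}\leq\epsilon_hh\}$ carries half of the mass of $\nu_h$ for large $h$. Every sequence of surfaces $\Sigma_h\in\mathcal G_h$ satisfies the assumption of Theorem \ref{jac}(1). Hence $\inf_{\mathcal G_h}\Theta_\Sigma(R)/\Theta_\Sigma(1)\geq e^{-o(h)}$, and so $Z_h(R)\geq e^{-o(h)}Z_h(1)$.\qed

\medskip
The singularity at $R=1$ is a first order transition of the worldsheet theory.

\begin{corollary}{\bf (Winding energy)}
Sample a pair $(\Sigma,\omega)$ with weight proportional to $F(\Sigma)e^{-\pi R^2\|\omega\|^2}d\Sigma$. Then $\E\|\omega\|^2/h$ tends to $0$ if $R>1$, and to $1/(\pi R^2)$ if $R<1$.
\end{corollary}

\noindent{\it Proof.} The function $h^{-1}\ln\big(Z_h(R)/RZ_h(1)\big)$ is convex in $R^2$, with derivative $-\pi\E\|\omega\|^2/h$. It converges to $\max(0,-\ln R^2)$, so the derivatives converge for $R\neq1$.\qed

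\medskip
The rest of this section proves Proposition \ref{typical}. Theorem \ref{jac} is proved in Section \ref{sec:theta}.

\subsection{The Liouville factor}

\begin{proposition}{\bf (Uniform Liouville bounds)}\label{liouville}
For every $\epsilon\in(0,1)$ and every surface,
$$\Lambda(\Sigma)\leq C_\epsilon^h\,e^{-(1-\epsilon)(\cL+\cS/2)}.$$
Under \eqref{nice} we have $\Lambda(\Sigma)\geq C^{-h}$.
\end{proposition}

We first explain how boundary values can be reduced to a constant mode. Let $U$ be a disc or an annulus with a rotation invariant metric, and let $M^U$ be the chaos of its Dirichlet GFF. Let $U'\subset U$ be compact and rotation invariant. For $P$ continuous on $U'$, put
$$\Psi(P)=\E\exp\Big(-\mu\int_{U'}e^{2P}\,dM^U\Big).$$
With a cutoff, the integral is a convex function of the pair formed by $P$ and the field. By Pr\'ekopa's theorem \cite{Pre}, applied to finite dimensional approximations, the expectation is then log-concave in $P$. This property survives the removal of the cutoff. Since $\Psi$ is also continuous and rotation invariant, Jensen's inequality gives
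\begin{equation}\label{average}
\Psi(P)\leq\Psi(\bar P),\qquad\text{where }\bar P\text{ is the angular average of }P.
\end{equation}

\begin{lemma}{\bf (Discs)}\label{disc}
Let $B\subset\Sigma$ be a conformally embedded unit disc on which the metric is at least $m^2|dz|^2$, with $m>0$ constant. Let $\xi$ be the angular mean of $\phi$ on $\partial B$. Then for all $p>0$,
$$\E\big[e^{-\mu M_\phi(B)}\,\big|\,\phi\text{ outside }B\big]\leq\min\big(1,C_p(m^2e^\xi)^{-p}\big).$$
\end{lemma}

\noindent{\it Proof.} By fact (a) of Section \ref{sec:gmc}, $M_\phi(B)$ is at least $m^4$ times the Euclidean chaos mass of $U'=\{|z|\leq1/2\}$. The angular average of the harmonic extension is the constant $\xi$. By \eqref{average}, the conditional expectation is at most $\E\exp(-\mu m^4e^{2\xi}M^U(U'))$. We conclude with fact (b).\qed

\medskip
In a collar, the potential forces a Brownian bridge to stay below a barrier. This mechanism comes from \cite{GRV}.

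\begin{lemma}{\bf (Collars)}\label{collar}
Let $e$ be short, with length $\ell$, and write $\eta^\pm=\eta^\pm_e(\phi)$. Then
$$\E\big[e^{-\mu M_\phi(\cC_e(1/2))}\,\big|\,\phi\text{ outside }\cC_e(1/2)\big]\leq C\ell\ln^2(1/\ell)\,(1+|\eta^+|+|\eta^-|)^2 .$$
\end{lemma}

\noindent{\it Proof.} The cylinder has conformal coordinates $(t,\vartheta)\in(0,t_e)\times\R/2\pi\Z$, with $10/\ell\leq t_e\leq2\pi^2/\ell$. In these coordinates the metric is at least $(\ell/2\pi)^2(dt^2+d\vartheta^2)$. We keep only the mass of $U'=\{1/2\leq t\leq t_e-1/2\}$. By \eqref{average} we may replace the harmonic extension by its angular average, which is affine in $t$. The angular mean $b_t$ of the field is then a standard Brownian bridge from $\eta^-$ to $\eta^+$, of duration $t_e$.

For integers $1\leq k\leq t_e-1$, consider the disjoint flat discs of radius $1/2$ centered at $(k,0)$. Let $\xi'_k$ be the circle averages on their boundaries. Each $\xi'_k-b_k$ is a centered Gaussian variable of bounded variance. The oscillation of the centered bridge on $[k-2,k+2]\cap[0,t_e]$ has uniform Gaussian tails. By a union bound, outside an event of probability $C\ell^{-1}e^{-\ln^2(1/\ell)/C}\leq C'\ell$,
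$$\max_tb_t\leq\max_k\xi'_k+\ln(1/\ell)+|\eta^+|+|\eta^-| .$$

Now condition on the field outside the discs and apply Lemma \ref{disc} with $m=\ell/4\pi$ and $p=1$. The conditional expectation is at most $C\ell$ whenever $\max_k\xi'_k\geq3\ln(1/\ell)$. With $H=4\ln(1/\ell)+|\eta^+|+|\eta^-|$, the quantity to be estimated is therefore at most $C\ell+\P(\max b\leq H)$. Finally
$$\P(\max b\leq H)=1-e^{-2(H-\eta^+)(H-\eta^-)/t_e}\leq8H^2/t_e .\qquad\qed$$

\medskip
\noindent{\it Proof of Proposition \ref{liouville}.} We write $\xi_i=\xi_i(\phi)$. Let $a_i=|D_i|/\pi$ and $a=|B_1|/4\pi$, so that $4a\leq a_i\leq C$. Set
$$G_1=\sum_{e,\pm}|\eta_e^\pm-\xi_{i(e,\pm)}|,\qquad G=G_1+\frac1\pi\sum_i\int_{D_i}(\phi-\xi_i).$$
The variable $G$ does not depend on $c$. It is the maximum of at most $2^{6h}$ linear functionals of $X$. By Lemma \ref{cells} and Cauchy--Schwarz, each of these is bounded by $C\sqrt h\,\|\nabla u\|_2$ on $H^1(\Sigma)$, so it has variance at most $Ch$. Thus $\E e^{qG}\leq C_q^h$ for every $q>0$.

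The integrand in \eqref{Lambda} equals $e^{G-a|\xi_1|}I$, where
$$I=\exp\Big(\sum_ia_i\xi_i+a|\xi_1|-G_1-\mu M_\phi(\Sigma)\Big).$$
Let $p,q>1$ be conjugate exponents. Integrating first in $c$, we get $\int e^{q(G-a|\xi_1|)}d\mathbf m\leq C_q^h$. By H\"older's inequality,
\begin{equation}\label{holder}
\Lambda\leq C_p^h\Big(\int I^p\,d\mathbf m\Big)^{1/p}.
\end{equation}

Condition on $\phi$ outside the disjoint sets $B_i$ and $\cC_e(1/2)$, and keep only the chaos inside them. We apply Lemmas \ref{disc} and \ref{collar} with $p\mu$ in place of $\mu$. In each disc, Lemma \ref{disc} with a large exponent gives
$$e^{pa_i\xi_i}\,\E\big[e^{-p\mu M_\phi(B_i)}\,\big|\,\text{outside}\big]\leq C_p\,e^{-4pa|\xi_i|}.$$
Thus each local constant mode is confined on both sides. In each collar we use
$$(1+|\eta_e^+|+|\eta_e^-|)^2\leq C\prod_\pm\exp\big(|\eta_e^\pm-\xi_{i(e,\pm)}|+a|\xi_{i(e,\pm)}|\big).$$
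Since the indices $i(e,\pm)$ are distinct, we obtain
\begin{equation}\label{Ip}
\int I^p\,d\mathbf m\leq C_p^h\prod_e\ell_e\ln^2(1/\ell_e)\int e^{-a\sum_i|\xi_i|}\,d\mathbf m .
\end{equation}

To bound the last integral, fix the modes of $\phi$ with $\lambda_j>\delta$. The component of $\phi$ in $E_\delta$, which includes $c$, has density at most
$$V^{-1/2}\prod_{0<\lambda_j\leq\delta}\frac{\sqrt{\lambda_j}}{2\pi}\leq e^{-\cS/2}$$
with respect to the Lebesgue measure of $E_\delta$. By Lemma \ref{small}, the map $\xi:E_\delta\to\R^n$ is injective with Jacobian at least $C^{-n}$. So it suffices to bound $\int_{\mathcal A}e^{-a|y|_1}dy$ for an affine subspace $\mathcal A\subset\R^n$. Add to $\mathcal A$ a unit cube of its orthogonal complement. The points of this cube have Euclidean norm at most $\sqrt n$, hence $\ell^1$ norm at most $n$. Therefore
$$\int_{\mathcal A}e^{-a|y|_1}dy\leq e^{an}\int_{\R^n}e^{-a|y|_1}dy\leq C^n .$$
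The last integral in \eqref{Ip} is thus at most $C^he^{-\cS/2}$. Taking $p$ close to $1$ in \eqref{holder} proves the upper bound.

Now assume \eqref{nice}. The covariance of $X$ is $2\pi\int_0^\infty(p_t(x,y)-1/V)\,dt$, where $p_t$ is the heat kernel. For $d(x,y)\leq6r$, the times $t\leq1$ contribute $-\ln d(x,y)+O(1)$, by the method of images and the bound $\inj\geq1/20$. The times $t\geq1$ contribute $O(1)$, by the spectral gap. Let $M^-_\epsilon$ be the analogue of $M_\epsilon$ for the field $-X$. By fact (c) there is an absolute constant $K_1$ such that each of the events
$$\big\{(M_\epsilon+M_\epsilon^-)(B(x_i,2r))\leq K_1\big\}$$
has probability at least $1/2$. These events are convex and symmetric in $X_\epsilon$. By the Gaussian correlation inequality \cite{Roy}, their intersection has probability at least $2^{-n}$. The discs $B(x_i,2r)$ cover $\Sigma$, so letting $\epsilon\to0$ gives $\P(M(\Sigma)\leq K_1n)\geq2^{-n}$. By \eqref{Lambda},
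$$\Lambda\geq\tfrac12\,\Gamma(2h-2)\,(\mu K_1n)^{2-2h}\,2^{-n}\geq C^{-h}.\qquad\qed$$

\subsection{The determinants}

\begin{lemma}\label{dets}
For every $\epsilon>0$ we have $\zeta_\Sigma(2)/\zeta_\Sigma'(1)\leq C_\epsilon^he^{(2+\epsilon)\cL+\cS}$. If there is no short geodesic, then $\zeta_\Sigma(2)/\zeta_\Sigma'(1)\geq C^{-h}$.
\end{lemma}

\noindent{\it Proof.} The Selberg trace formula \cite[Ch.~9]{Bus} reads $\tr e^{-t\Delta}=Vk_t+\mathcal T(t)$. Here $k_t$ is the diagonal heat kernel of $\HH$, and
$$\mathcal T(t)=\sum_\beta\sum_{m\geq1}\frac{\ell_\beta}{2\sinh(m\ell_\beta/2)}\,\frac{e^{-t/4-m^2\ell_\beta^2/4t}}{\sqrt{4\pi t}} .$$
Termwise integration gives $\ln\zeta_\Sigma(s)=-\int_0^\infty\mathcal T(t)e^{-s(s-1)t}dt/t$ for $s>1$. Letting $s\downarrow1$, we find for every $t_0\geq1$
\begin{equation}\label{zetaprime}
\ln\zeta'_\Sigma(1)=\ln t_0+\gamma_E-\int_0^{t_0}\mathcal T(t)\frac{dt}t-\sum_{j\geq1}\int_{t_0}^\infty e^{-\lambda_jt}\frac{dt}t+V\int_{t_0}^\infty k_t\frac{dt}t ,
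\end{equation}
where $\gamma_E$ is Euler's constant. In particular $\zeta'_\Sigma(1)\leq C^h$. In the absence of short geodesics, \eqref{count} gives $\zeta_\Sigma(2)\geq C^{-h}$. This proves the second claim.

For the first claim, consider the first integral in \eqref{zetaprime}. A short geodesic $e$, with its two orientations, contributes at most
$$z_e=-2\sum_{m\geq1}\ln(1-e^{-m\ell_e}).$$
By \eqref{count}, all the other geodesics together contribute at most $C_{t_0}h$.

Next consider the sum over $j$. We have $\dim E_\delta\leq n$ by Lemma \ref{small}, so the eigenvalues $\lambda_j\leq\delta$ contribute at most $\cS+n$. The others contribute at most $\delta^{-1}e^{-\delta(t_0-1)}\tr e^{-\Delta}$. The trace formula and \eqref{count} give $\tr e^{-\Delta}\leq C(h+\cL)$. For $t_0$ large we conclude that
$$-\ln\zeta'_\Sigma(1)\leq\sum_ez_e+\cS+\epsilon\cL+C_\epsilon h .$$
Keeping only the short geodesics in the product defining $\zeta_\Sigma(2)$, we also have
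$$\zeta_\Sigma(2)\leq\prod_ee^{-z_e}(1-e^{-\ell_e})^{-2}\leq C^he^{2\cL-\sum_ez_e}.\qquad\qed$$

\medskip
We now multiply the bounds of Lemma \ref{dets}, Proposition \ref{liouville} and Lemma \ref{small}. The exponent is
$$(2+\epsilon)\cL+\cS-(1-\epsilon)(\cL+\cS/2)+(\cL-\cS)/2=(3/2+2\epsilon)\cL+\epsilon\cS/2 .$$
Using $\cS\leq\cL+Ch$ and taking $\epsilon=1/20$, we arrive at
\begin{equation}\label{density}
F(\Sigma)\Theta_\Sigma(1)\leq C^h\prod_{e\text{ short}}\ell_e^{-5/3}\quad\text{on }\cM_h,\qquad F(\Sigma)\geq C^{-h}\quad\text{under \eqref{nice}}.
\end{equation}

\subsection{Integration over moduli space}

By a multicurve we mean a set of pairwise disjoint simple closed geodesics.

\begin{lemma}\label{multi}
Let $w\geq0$ have bounded support and satisfy $\int_0^\infty w(\ell)\ell\,d\ell<\infty$. Then for $0\leq k\leq3h-3$,
$$\int_{\cM_h}\ \sum_{\text{multicurves }\{\beta_1,\dots,\beta_k\}}\ \prod_{j=1}^kw(\ell_{\beta_j})\,d\Sigma\leq C_w^h\,h^{2h-k/3}.$$
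\end{lemma}

\noindent{\it Proof.} The topological type of a multicurve is a connected graph with $k$ edges. Its vertices $v=1,\dots,m$ are the complementary pieces, with genus $g_v$ and $n_v$ boundary circles. We have
$$\sum n_v=2k,\qquad\sum g_v=h-1-k+m,\qquad m\leq2h-2 .$$
By Mirzakhani's integration formula \cite{Mir1} and \eqref{vol}, one type contributes at most $C_w^h\prod_v(2g_v-2+n_v)!$, divided by the number of automorphisms of the graph. Counting pairings of half edges, the total is at most
$$C_w^h\sum_m\frac1{m!}\sum_{(g_v,n_v)_v}(2k-1)!!\prod_v\frac{(2g_v-2+n_v)!}{n_v!}.$$
There are at most $C^h$ terms. We have $(2k-1)!!\leq(6h)^k$ and $1/m!\leq e^{2h}(2h)^{-m}$. The factor of a vertex is at most $1$ if $g_v=0$, and at most $(2h)^{2g_v-2}$ otherwise.

Let $m_0$ be the number of vertices of genus zero. They have $n_v\geq3$, so $m_0\leq2k/3$. The total power of $h$ is therefore at most
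$$k-m+2(h-1-k+m)-2(m-m_0)\leq2h-k+m_0\leq2h-k/3 .\qquad\qed$$

\medskip
\noindent{\it Proof of Proposition \ref{typical}.} The lower bound follows from \eqref{density}, \eqref{nice} and \eqref{vol}.

The short geodesics form a multicurve. Apply Lemma \ref{multi} with $w(\ell)=\ell^{-11/6}1_{\ell\leq1/10}$ and sum over $k$. With \eqref{density}, this gives
$$\int e^{\cL/6}\,d\nu_h\leq C^h(2h)! .$$
The upper bound on $Z_h(1)$ follows. We also get $\nu_h(\cL>K_0h)\leq e^{-K_0h/6}C^h(2h)!$, which is $o(Z_h(1))$ if $K_0$ is large.

If $A_\rho>\epsilon h$, Lemma \ref{disjoint} provides a multicurve with $k\geq\epsilon h/C_\rho$ components which contains the short geodesics. Lemma \ref{multi} with $w(\ell)=\max(1,\ell^{-5/3})1_{\ell<2\rho}$ then gives
$$\nu_h(A_\rho>\epsilon h)\leq C_\rho^h\,h^{2h-\epsilon h/3C_\rho}=o(Z_h(1)).\qquad\qed$$

\section{The theta function of a large surface}\label{sec:theta}

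The number $\Theta_\Sigma(1)$ is the mean of the fourth power of Riemann's theta function, suitably normalized. So we have to show that this function is nearly flat. We shall first average it over $N=\lceil\epsilon h\rceil$ points of the surface, which produces a function whose logarithm is almost subharmonic. We then remove the points at a small cost.

\subsection{Factorization}

Let $J=H^1(\Sigma,\R)/H^1(\Sigma,\Z)$, with the flat metric given by the norm of harmonic forms. It has volume one. Let $\omega_1,\dots,\omega_h$ be an orthonormal basis of holomorphic $1$-forms, and write
$$\alpha=\frac1{\sqrt2}\sum_a(z_a\bar\omega_a+\bar z_a\omega_a).$$
Then $\|\alpha\|^2=\sum|z_a|^2$, and the Laplacian of $J$ is $\triangle=4\sum_a\partial_{z_a}\partial_{\bar z_a}$.

By Riemann's theorem, we can view the normalized square of the theta function,
$$T=\det(2\operatorname{Im}\tau)^{1/2}\,e^{-2\pi\operatorname{Im}u\cdot(\operatorname{Im}\tau)^{-1}\operatorname{Im}u}\,|\theta(u,\tau)|^2,$$
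as a function of a line bundle of degree $h-1$. Here $\tau$ is the period matrix. This function vanishes on the bundles that have a holomorphic section. Identify the bundles of degree $h-1$ with $J$. Then $Te^{\pi\|\alpha\|^2}$ is the squared modulus of a holomorphic function, whose divisor is the theta divisor.

Expanding $|\theta|^2$ and applying Poisson summation in one of the two indices gives the classical Fourier series of $T$. Its coefficient at $\omega\in H^1(\Sigma,\Z)$ has modulus $e^{-\pi\|\omega\|^2/2}$. Hence $\int_JT=1$, and by Parseval's identity
\begin{equation}\label{parseval}
\Theta_\Sigma(1)=\int_JT^2\leq\max T .
\end{equation}

Let $1\leq N\leq h-1$. Fix a smooth Hermitian line bundle of degree $h-1+N$, with a unitary connection $\nabla$ of constant curvature. The connection $\nabla+2\pi i\alpha$ has the same curvature. It defines a holomorphic bundle $L_\alpha$, with
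$$\db_\alpha=\db_0+\sqrt2\,\pi i\sum_az_a\bar\omega_a .$$
As $\alpha$ runs over $J$, we obtain every holomorphic line bundle of this degree. Let $U\subset J$ be the set where $H^1(L_\alpha)=0$, that is, where $\dim H^0(L_\alpha)=N$. By Serre duality, its complement is the image of the effective divisors of degree $h-1-N$. It is thus an analytic set of codimension at least two.

For $\alpha\in U$, let $s_1,\dots,s_N$ be an orthonormal basis of $H^0(L_\alpha)$. For $y\in\Sigma^N$ put
$$p(\alpha,y)=|\det s_j(y_i)|^2,\qquad T_y(\alpha)=T\big(L_\alpha(-y_1-\dots-y_N)\big).$$
Then $\int p(\alpha,y)\,dy=N!$, and $T_y$ is a translate of $T$. Finally let $w_{aj}$ be the solution of least norm of $\db_\alpha w=\bar\omega_as_j$, and define
$$\cK(\alpha)=\sum_{a,j}\|w_{aj}\|^2 .$$
The first identity in the next lemma is a form of Fay's formula \cite{Fay}.

\begin{lemma}{\bf (Factorization)}\label{factor}
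There are a continuous function $W\geq0$ on $\Sigma^N$, not identically zero, and a smooth, positive and bounded function $Y$ on $U$, such that
$$T_y(\alpha)W(y)=Y(\alpha)p(\alpha,y),\qquad\int_JY=\frac1{N!}\int_{\Sigma^N}W,\qquad\triangle\ln Y=8\pi^2\cK-4\pi h .$$
\end{lemma}

\noindent{\it Proof.} Locally on $U$, choose a basis $s_j^\alpha$ of $H^0(L_\alpha)$ which depends holomorphically on $\alpha$. Let $\mathrm{Gr}(\alpha)$ be its Gram determinant. Suppose that the $y_i$ are distinct. The evaluation map at these points is a two term complex which computes the cohomology of $L_\alpha(-\sum y_i)$. Its determinant $\det s_j^\alpha(y_i)$ is therefore a local equation of the translated theta divisor, with multiplicity one \cite[Ch.~IV]{ACGH}.

It follows that $Y_y=T_y/p(\cdot,y)$ is smooth and positive on $U$, and that
\begin{equation}\label{plh}
\ln Y_y=\ln\mathrm{Gr}-\pi\|\alpha\|^2+\text{a pluriharmonic function}.
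\end{equation}
So $\ln(Y_y/Y_{y'})$ is pluriharmonic on $U$ for any two such configurations. By Hartogs' theorem it extends to the compact torus $J$, hence it is constant.

Let $Y=Y_{y'}$ for a fixed $y'$. Let $W(y)$ be the constant $Y/Y_y$, and set $W=0$ on the diagonals. This gives the first identity. The function $W$ is continuous because, near any $y$, it equals $Y(\alpha)p(\alpha,y)/T_y(\alpha)$ for a suitable fixed $\alpha$. Integrating in $y$ we get $N!\,Y(\alpha)=\int T_y(\alpha)W(y)\,dy$. This shows that $Y$ is bounded, and integrating in $\alpha$ gives the second identity.

At a point where the $s_j^\alpha$ are orthonormal, we have
$$\partial_{z_a}\partial_{\bar z_a}\ln\mathrm{Gr}=\sum_j\|(1-\Pi)\partial_{z_a}s_j^\alpha\|^2,$$
where $\Pi$ is the orthogonal projection on $H^0(L_\alpha)$. Differentiating $\db_\alpha s_j^\alpha=0$ shows that $(1-\Pi)\partial_{z_a}s_j^\alpha=-\sqrt2\,\pi i\,w_{aj}$. The third identity now follows from \eqref{plh}.\qed

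\subsection{Flatness of the theta function}

The main estimate says that $\triangle\ln Y$ is almost nonnegative everywhere.

\begin{lemma}{\bf (Curvature)}\label{curv}
Fix $\epsilon\in(0,1/2)$ and let $N=\lceil\epsilon h\rceil$. Along any sequence of surfaces converging to $\HH$,
$$\inf_{\alpha\in U}\cK(\alpha)\geq\frac h{2\pi}-o(h).$$
\end{lemma}

\noindent{\it Proof of Theorem \ref{jac}.} Fix $R\geq1$ and $\epsilon$. By Lemmas \ref{factor} and \ref{curv}, $\triangle\ln Y\geq-\delta_hh$ on $U$, with $\delta_h\to0$. Let $\alpha_0\in U$, and lift $Y$ to $H^1(\Sigma,\R)$. The function $\ln Y+\frac14\delta_h\|\alpha-\alpha_0\|^2$ is subharmonic off a polar set and locally bounded above. It therefore extends to a subharmonic function.

Average it against the Gaussian kernel of $e^{t\triangle}$ centered at $\alpha_0$, and use Jensen's inequality. This gives
$$\ln Y(\alpha_0)\leq\delta_hht+\ln\,(e^{t\triangle}Y)(\alpha_0).$$
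Take $t=R^2/4\pi$. By its Fourier series, the heat kernel of $J$ at this time is bounded by $\Theta_\Sigma(R)$. Hence
\begin{equation}\label{flatY}
\sup Y\leq e^{o(h)}\,\Theta_\Sigma(R)\int_JY .
\end{equation}

We now remove the $N$ points. The unit disc of $\HH$ centered at a lift of $x$ covers its image with multiplicity at most $C/\min(1,\inj x)$. The mean value inequality therefore gives, for all $\alpha$,
\begin{equation}\label{bound}
\sum_j|s_j(x)|^2\leq b(x):=\frac C{\min(1,\inj x)} .
\end{equation}
In $\cC_e(1)$ the injectivity radius is comparable to $\ell_e\cosh\sigma$, so $\int_\Sigma b\leq C(h+\cL)$. By Hadamard's inequality, $p(\alpha,y)\leq\prod_ib(y_i)$.

Let $y^*$ maximize $W(y)/\prod_ib(y_i)$, and call the maximum $W^*$. Lemma \ref{factor} gives
$$T_{y^*}(\alpha)\leq\frac{\sup Y}{W^*}\quad(\alpha\in U),\qquad\qquad\int_JY\leq\frac{W^*}{N!}\Big(\int_\Sigma b\Big)^N .$$
The function $T_{y^*}$ is a translate of $T$, and $U$ is dense. Combining these bounds with \eqref{parseval} and \eqref{flatY}, we obtain
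$$\Theta_\Sigma(1)\leq\max T\leq e^{o(h)}\,\Theta_\Sigma(R)\Big(\frac{C(h+\cL)}N\Big)^N .$$
If $\cL=O(h)$, the last factor is at most $\exp(C'h\,\epsilon\ln(1/\epsilon))$ for large $h$, with $C'$ independent of $\epsilon$. Since $\epsilon$ is arbitrary, claim (1) follows.

For claim (2) we need an estimate at large radius. Each nonzero $\omega\in H^1(\Sigma,\Z)$ is the differential of a map $\Sigma\to\R/\Z$. By the coarea formula, some regular level set has length at most $\int|\omega|\leq\sqrt V\|\omega\|$. Straighten its components and discard the contractible ones. We get a finite multiset of oriented primitive closed geodesics, of total length $l\leq\sqrt V\|\omega\|$. This multiset is Poincar\'e dual to $\omega$, so it determines $\omega$. For $q\geq2$ we have
$$\pi R^2\|\omega\|^2\geq\frac{\pi R^2l^2}V\geq ql-\frac{q^2V}{4\pi R^2}.$$
Summing over multisets and using \eqref{count},
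$$\Theta_\Sigma(R)\leq e^{q^2V/4\pi R^2}\prod_\beta(1-e^{-q\ell_\beta})^{-1}\leq\exp\Big(\frac{q^2h}{R^2}+2\cL+Che^{-q/10}\Big).$$
Suppose that $\cL=o(h)$. Taking $q$ large and then $R$ large, claim (1) yields $\Theta_\Sigma(1)=e^{o(h)}$. This gives claim (2) for $R\geq1$ by monotonicity, and for $R<1$ by \eqref{dual}.\qed

\subsection{Bergman kernels and curvature}

It remains to prove Lemma \ref{curv}. Let $L$ be a holomorphic Hermitian line bundle of constant curvature and degree $2s(h-1)$, with $1/2<s\leq1$. The canonical bundle $K$ has $s=1$, and $L_\alpha$ has $s=\frac12+\frac N{2h-2}$. The Bergman kernel of $L$ is $B_L(x,y)=\sum_js_j(x)\otimes s_j(y)^*$, where $(s_j)$ is an orthonormal basis of $H^0(L)$.

Identify an embedded geodesic disc with a centered disc of the Poincar\'e model. There, $L$ has a holomorphic frame $\mathbf e$ with $|\mathbf e|^2=(1-|z|^2)^{2s}$. On the whole of $\HH$, the Bergman kernel of this model is
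$$B_s(x,y)=\frac{2s-1}{4\pi}(1-t)^s\,P(x,y),\qquad t=\tanh^2\frac{d(x,y)}2,$$
where $P$ is parallel transport along the geodesic. The next lemma follows the usual proof of Kazhdan's theorem \cite{Kaz}, with extra care in the collars.

\begin{lemma}{\bf (Bergman kernels)}\label{berg}
Consider a sequence of surfaces converging to $\HH$, carrying bundles $L$ as above with $s$ in a compact subset of $(1/2,1]$. For every $\rho$ there are sets $\mathcal G\subset\Sigma$, of area $V-o(V)$, such that the discs $B(y,\rho)$ with $y\in\mathcal G$ are embedded and
$$\sup_{y\in\mathcal G}\ \sup_{x,x'\in B(y,\rho)}|B_L(x,x')-B_s(x,x')|\longrightarrow0 .$$
\end{lemma}

\noindent{\it Proof.} If $D\subset\Sigma$ is open, restriction to $D$ decreases norms. So $B^D-B_L$ is a positive semidefinite kernel on $D$, where $B^D$ is the Bergman kernel of $L|_D$.

We first show that
\begin{equation}\label{collarmass}
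\int_{\cC_e(1)}B_L(x,x)\,dx\leq C .
\end{equation}
Take $D=\cC_e(2)$, with flat conformal coordinate $u+i\vartheta$, $\vartheta\in\R/2\pi\Z$, and write $\cC_e(1)=\{|u|<u_0\}$. On $D$ the bundle has a holomorphic frame of squared norm $e^{2\nu_0u}(\ell_e\cosh\sigma)^{-2s}$, for some real $\nu_0$. Multiplying it by $e^{m(u+i\vartheta)}$, $m\in\Z$, gives an orthogonal basis. The elements of this basis have mass densities proportional to
$$e^{2\nu u}(\ell_e\cosh\sigma)^{2-2s}\,du\,d\vartheta,\qquad\nu\in\nu_0+\Z .$$
The weight $(\ell_e\cosh\sigma)^{2-2s}$ is at most $1$ for $|u|<u_0$. It is at least $1$ on $\{u_0\leq|u|\leq u_0+2\}$, a set contained in $D$. So the fraction of the mass lying in $\cC_e(1)$ is at most $\min(1,e^{-2|\nu|}/2|\nu|)$. Summing over $\nu$ proves \eqref{collarmass}.

On the thick part $B_L(x,x)\leq C$, as in \eqref{bound}. Hence, for $\rho'\geq1$, the integral of $B_L(x,x)$ over $\{\inj<\rho'\}$ is at most $CA_{\rho'}$. Let $\rho'\to\infty$ along the sequence, slowly enough that $A_{2\rho'}=o(V)$. The Bergman kernels of the discs of radius $\rho'$ converge to $B_s$ locally uniformly, as one sees in the basis of monomials. Therefore
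$$B_L(x,x)\leq\frac{2s-1}{4\pi}+o(1)\qquad\text{on }\{\inj\geq\rho'\}.$$
On the other hand, by Riemann--Roch, $\int_\Sigma B_L(x,x)\,dx\geq(2s-1)(h-1)=\frac{2s-1}{4\pi}V$. It follows that
$$\int_\Sigma\Big|B_L(x,x)-\frac{2s-1}{4\pi}\Big|\,dx=o(V).$$

By Fubini and Markov's inequality, for $y$ outside a set of area $o(V)$, we have $\inj y\geq2\rho'$ and the positive semidefinite kernel $B^{B(y,\rho')}-B_L$ has trace $o(1)$ over $B(y,\rho+1)$. By the mean value inequality, its diagonal is then $o(1)$ on $B(y,\rho)$. By Cauchy--Schwarz, the same holds off the diagonal.\qed

\medskip
\noindent{\it Proof of Lemma \ref{curv}.} Choose an arbitrary $\alpha\in U$ on each surface, and write $L=L_\alpha$. For large $h$ we have $s\in[\frac{1+\epsilon}2,1]$. Constants in this proof may depend on $\epsilon$.

Let $\Phi_{aj}=\bar\omega_as_j$, an $L$-valued $(0,1)$-form, and let $\Box=\db\db^*$. For every $L$-valued $(0,1)$-form $\psi_{aj}$ of Sobolev class $H^2$,
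\begin{equation}\label{var}
\|w_{aj}\|^2\geq2\operatorname{Re}\langle w_{aj},\db^*\psi_{aj}\rangle-\|\db^*\psi_{aj}\|^2=2\operatorname{Re}\langle\Phi_{aj},\psi_{aj}\rangle-\langle\Box\psi_{aj},\psi_{aj}\rangle .
\end{equation}
The kernel $\Gamma(x,y)=\sum_{a,j}\Phi_{aj}(x)\otimes\Phi_{aj}(y)^*$ is the product of $B_L$ and $\overline{B_K}$. Its model on $\HH$ is $\Gamma_0P$, where $P$ is now parallel transport in $\Lambda^{0,1}\otimes L$ and
$$\Gamma_0=\frac{2s-1}{16\pi^2}(1-t)^{1+s}.$$

The operator $\Box$ on $\HH$ has the fundamental solution $gP$, where
$$g=\frac1{2\pi}(1-t)^{1-s}f(t),\qquad f(t)=\int_t^1(1-u)^{2s-2}\frac{du}u .$$
Let us check this. With the pole at the origin, $gP$ is a constant multiple of $f(t)(1-t)^{-2s}\,d\bar z\otimes\mathbf e$, with $t=|z|^2$. In general
$$\db^*\big(\varphi\,d\bar z\otimes\mathbf e\big)=-\tfrac12(1-t)^{2-2s}\,\partial_z\big((1-t)^{2s}\varphi\big)\,\mathbf e .$$
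Applied to our form this gives a constant multiple of $\mathbf e/z$, which is holomorphic away from the origin. At the origin $g=\frac1\pi\ln\frac1d+O(1)$. This is the correct singularity, since $\Box$ differs from $\frac12\nabla^*\nabla$ by a constant.

In the variable $t$, the area element of $\HH$ is $4\pi(1-t)^{-2}dt$. Moreover $\int_0^1f(t)\,dt=1/(2s-1)$. We obtain the key identity
\begin{equation}\label{key}
\int_\HH g\,\Gamma_0=\frac1{2\pi}\cdot\frac{2s-1}{16\pi^2}\cdot4\pi\int_0^1f(t)\,dt=\frac1{8\pi^2}.
\end{equation}
At large distance $d$, both $g$ and its derivative are $O(e^{-sd})$, while $\Gamma_0=O(e^{-(1+s)d})$. Since $s>1/2$, we have $g\in L^2(\HH)$ and $\Gamma_0\in L^1(\HH)$. This is where the $N$ points are needed.

Let $g_\rho$ be $g$ cut off smoothly between the distances $\rho-1$ and $\rho$. Then $\Box(g_\rho P)$ is the Dirac kernel plus a remainder $R_\rho$. The remainder is supported at distances in $[\rho-1,\rho]$, and $\|R_\rho\|_{L^2(\HH)}\leq Ce^{-(s-1/2)\rho}$.

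Fix $\rho$, and apply Lemma \ref{berg} to $L$ and to $K$ with radius $3\rho$. We get a set $\mathcal G$ of area $V-o(V)$ such that $\Gamma=\Gamma_0P+o(1)$ on $B(y,3\rho)$, uniformly in $y\in\mathcal G$. In \eqref{var} we take
$$\psi_{aj}(x)=\int_{\mathcal G}g_\rho(x,y)P(x,y)\Phi_{aj}(y)\,dy,\qquad\text{so that}\qquad\Box\psi_{aj}=1_{\mathcal G}\Phi_{aj}+R_\rho(1_{\mathcal G}\Phi_{aj}).$$
After summation over $a$ and $j$, three terms appear. The parallel transports cancel in the first, which gives
$$\sum_{a,j}\langle\Phi_{aj},\psi_{aj}\rangle=V\int_\HH g_\rho\Gamma_0+o(V).$$
The second is $\sum_{a,j}\langle1_{\mathcal G}\Phi_{aj},\psi_{aj}\rangle$. It differs from the first by at most $C\|g_\rho\|_{L^1}|\Sigma\setminus\mathcal G|=o(V)$. For the third, Cauchy--Schwarz in $x$ gives
\begin{align*}
\Big|\sum_{a,j}\langle R_\rho(1_{\mathcal G}\Phi_{aj}),\psi_{aj}\rangle\Big|&\leq\int_{\mathcal G}\int_{\mathcal G}|\Gamma(y,y')|\int|R_\rho(x,y)|\,g_\rho(x,y')\,dx\,dy'\,dy\\
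&\leq V\,\|R_\rho\|_{L^2}\|g\|_{L^2}\|\Gamma_0\|_{L^1}+o(V),
\end{align*}
because only pairs with $d(y,y')\leq2\rho$ contribute. Altogether
$$\frac{\cK(\alpha)}V\geq\int_\HH g_\rho\Gamma_0-Ce^{-\epsilon\rho/2}-o(1).$$
Let $\rho\to\infty$. By \eqref{key}, $\liminf\cK/V\geq1/8\pi^2$. Since $V=4\pi(h-1)$, this is the claim.\qed

\section{Perspectives and Conjectures}\label{sec:persp}

\subsection{Beyond exponential order}

The exact formula \eqref{GK} remains open. We have not shown that $(Z_h(1)/(2h)!)^{1/h}$ converges, although the value of such a limit would depend on conventions. Nor have we compared a finite radius with the noncompact theory $Z_h^\infty=\int F\,d\Sigma$ at exponential precision. Proposition \ref{typical} only shows that $Z_h^\infty$ obeys the same factorial bounds. The missing step is to prove that $\cL=o(h)$ on the surfaces that matter. The following consequence of \eqref{GK} is a natural next target.

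\begin{conjecture}
For $R>1$, the ratio $Z_h(R)/(RZ_h^\infty)$ converges to $\dfrac{\pi/R}{\sin(\pi/R)}$ as $h\to\infty$.
\end{conjecture}

\subsection{Jacobians and random lattices}

By Siegel's mean value theorem, the average of the theta series over all lattices of covolume one in $\R^{2h}$ is $1+R^{-2h}$. Theorem \ref{jac}(2) says that Jacobians have the same exponential rate. It applies to any sequence of surfaces whose systole tends to infinity, for instance a tower of congruence covers. The proof also gives $\max T=e^{o(h)}$ for such sequences. It would be interesting to know whether $\Theta_\Sigma(R)$ tends to $1$ along them when $R>1$.

\appendix
\section{Geometric estimates}

\noindent{\it Proof of Lemma \ref{cells}.} Assign each point of $\Sigma^\circ\cup\bigcup B_i$ to the nearest $x_i$. Assign what remains of each half of $\cC_e(1)$ to $i(e,\pm)$. The cells have bounded area.

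The discs $B(x_i,10r)$ and the annuli $\{1/2\leq\ell_e\cosh\sigma\leq2\}$ have uniformly bounded geometry and bounded overlap. The Poincar\'e and trace inequalities on them control every term except the integrals over the half collars. They also control $\int(u(\sigma_0,\theta)-\xi_{i(e,+)}(u))^2d\theta$, where $\ell_e\cosh\sigma_0=1$.

If $f(\sigma_0)=0$, integration by parts gives
$$\int_0^{\sigma_0}f^2\cosh\sigma\,d\sigma=-2\int_0^{\sigma_0}ff'\sinh\sigma\,d\sigma,\qquad\text{hence}\qquad\int_0^{\sigma_0}f^2\cosh\sigma\,d\sigma\leq4\int_0^{\sigma_0}f'^2\cosh\sigma\,d\sigma .$$
Apply this to $f=u(\cdot,\theta)-u(\sigma_0,\theta)$ and use $\ell_e\sinh\sigma_0\leq1$. This handles one half of the collar, and the other half is symmetric.\qed

\medskip
\noindent{\it Proof of Lemma \ref{disjoint}.} If $\inj x<\rho$, the shortest geodesic loop at $x$ is simple. It is homotopic to a simple closed geodesic $\beta$ of length $\ell<2\rho$. In the cylindrical cover associated with $\beta$, the point $x$ lies in the region $\cosh\sigma\sinh(\ell/2)<\sinh\rho$, whose area is at most $4\sinh\rho$. So there are at least $A_\rho/(4\sinh\rho)$ such geodesics.

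Suppose that one of them, $\beta$, crosses another. Neither can enter a collar deeply, so the collar theorem gives $\inj\geq1/C_\rho$ on $\beta$. Each of these geodesics that crosses $\beta$ yields a loop of length at most $4\rho$ at a fixed point of $\beta$, and different geodesics yield different homotopy classes. By comparing areas in $\HH$, there are at most $C_\rho$ of them. A maximal disjoint subfamily containing the short geodesics therefore has the required size.\qed

\medskip
\noindent{\it Proof of Lemma \ref{small}.} We compare $\Sigma$ with a weighted graph, as in \cite{Bur}. The vertices are $1,\dots,n$. Two of them are joined by an edge of conductance $1$ if $d(x_i,x_j)\leq5r$; this edge is realized by the geodesic segment. For each short $e$ we join $i(e,-)$ to $i(e,+)$ by an edge of conductance $\ell_e$. This edge is realized by the line $\theta=0$ across $\cC_e(1)$, completed by two short segments.

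The graph is connected and has bounded degree. Every loop of $\Sigma$ is homotopic to a loop of the graph. Write $E$ for the set of edges, $\kappa_\varepsilon$ for the conductances, and $\mathcal E(y)=\sum_\varepsilon\kappa_\varepsilon y_\varepsilon^2$ for $y\in\R^E$. Let $d:\R^n\to\R^E$ be the discrete gradient. Let $\mathcal N$ be the sum, over spanning trees, of the product of the conductances. Keeping a single tree gives $\mathcal N\geq e^{-\cL}$.

For a $1$-form $\omega$ on a collar, Cauchy--Schwarz and $\int_\R d\sigma/\cosh\sigma=\pi$ give
\begin{equation}\label{across}
\ell_e\Big(\int d\theta\int|\omega(\partial_\sigma)|\,d\sigma\Big)^2\leq\pi\int_{\cC_e(1)}|\omega|^2 .
\end{equation}
Take $\omega=du$. Together with Lemma \ref{cells} and the local Poincar\'e inequalities, this yields $\mathcal E(d\xi(u))\leq C\|\nabla u\|_2^2$.

Lemma \ref{cells} also gives $\|u\|_2^2\leq C\sum\xi_i(u)^2+C\|\nabla u\|_2^2$. If $\delta$ is small, the last term can be absorbed for $u\in E_\delta$, which proves the first claim. By the min-max principle, the $j$-th eigenvalue of the graph is then at most $C\lambda_j$ whenever $\lambda_j\leq\delta$. All its eigenvalues are at most $C$. By the matrix-tree theorem, the product of the nonzero ones is $n\mathcal N$. Hence
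\begin{equation}\label{tree}
e^{-\cL}\leq\mathcal N\leq C^he^{-\cS},
\end{equation}
which proves the bound on $\cS$.

Finally let $\omega\in H^1(\Sigma,\Z)$, and let $y_\omega\in\R^E$ be its integrals along the edges. We claim that $\mathcal E(y_\omega)\leq C\|\omega\|^2$. For the short segments this is the mean value inequality for harmonic forms. For the line across a collar, Stokes' theorem shows that the integral differs from its average over $\theta$ by integrals along boundary arcs. These are again controlled by the mean value inequality, and the average is controlled by \eqref{across}.

Since the periods are integers, $y_\omega\in k+d\R^n$ for some $k\in\Z^E$. The class $[k]\in\Z^E/d\Z^n$ determines $\omega$. For an absolute constant $\kappa>0$ we therefore have
$$\Theta_\Sigma(1)\leq\sum_{[k]}e^{-\kappa\min_\varphi\mathcal E(k+d\varphi)}=\Big(\frac\kappa\pi\Big)^{\frac{n-1}2}\mathcal N^{1/2}\sum_{[k]}\int_{\R^{n-1}}e^{-\kappa\mathcal E(k+d\varphi)}\,d\varphi .$$
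Here $\varphi_1=0$, and we used that the determinant of the reduced Laplacian is $\mathcal N$. Folding $\varphi$ into the unit cube turns the sum over classes into a sum over all $k\in\Z^E$. The sum of the integrals is thus at most
$$\prod_{\varepsilon\in E}\ \sup_{x\in\R}\ \sum_{j\in\Z}e^{-\kappa\kappa_\varepsilon(j+x)^2}\leq C^he^{\cL/2}.$$
With \eqref{tree}, this gives $\Theta_\Sigma(1)\leq C^he^{(\cL-\cS)/2}$.\qed

\end{document}
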